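\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ad}{Ad}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\RR{\mathbb R}
\def\PP{\mathbb P}
\def\cB{\mathcal B}
\def\cP{\mathcal P}
\def\cL{\mathcal L}
\def\cA{\mathcal A}
\def\cO{\mathcal O}
\def\cK{\mathcal K}
\def\cS{\mathcal S}
\def\HH{\mathrm H}
\def\BB{\mathbf B}
\def\ii{\mathbf i}

\begin{document}

\title[Branching for foldings and symmetric pairs]{A Littlewood--Richardson rule for\\ foldings and symmetric pairs}
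\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a positive combinatorial rule for restricting a simple module over a complex semisimple Lie algebra $\lie g$ to the fixed subalgebra $\lie g^\sigma$. Here $\sigma$ is an arbitrary involution of $\lie g$, or an arbitrary diagram automorphism of a simple $\lie g$. The multiplicities count elements of Kashiwara crystals of $\lie g$, realized as paths, which satisfy Littelmann's dominance condition and whose initial direction lies in an explicit set. The rule holds for all highest weights and is uniform in the type. In particular it covers $(E_6,F_4)$, $(E_7,A_7)$ and $(E_8,D_8)$. The main ingredient is an extension of the Cartan--Helgason theorem to Demazure modules, which rests on a vanishing theorem valid for every connected reductive spherical subgroup.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

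Let $G$ be a simply connected complex semisimple group with Lie algebra $\lie g$, and let $\sigma$ be an automorphism of $G$ of finite order. The fixed subgroup $H=G^\sigma$ is connected and reductive, so each simple $G$-module decomposes into simple $H$-modules:
\begin{equation}\label{eq:branching}
V_\lambda\cong\bigoplus_\mu (V^H_\mu)^{\oplus m_{\lambda,\mu}}.
\end{equation}
We want to express $m_{\lambda,\mu}$ as the cardinality of an explicit set. The two basic cases are \emph{foldings}, where $\sigma$ is a diagram automorphism, and \emph{symmetric pairs}, where $\sigma^2=1$. The second case amounts to restricting the finite-dimensional representations of a real semisimple group to a maximal compact subgroup.

For Levi subalgebras and for the diagonal in $\lie g\times\lie g$ such a problem is solved by crystal bases, because these embeddings can be quantized. Foldings behave differently. Berenstein and Greenstein showed that even $\lie{sp}_4\subset\lie{sl}_4$ has no naive quantum deformation \cite[Appendix A]{BG}. Their quantum foldings, like Lusztig's folding of crystals \cite[\S14.4]{Lus}, lead to the Langlands dual of $\lie g^\sigma$, and so they do not describe \eqref{eq:branching}. We show that the crystals of $\lie g$ nevertheless control the restriction to $\lie g^\sigma$ itself.

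Our natural setting is a connected reductive subgroup $H\subset G$ which is \emph{spherical}, that is, has a dense orbit in the flag variety of $G$. Fixed subgroups of involutions are spherical, and so is $G_2\subset \mathrm{Spin}_8$ \cite{Kr}. We call a pair $B\supset T$, consisting of a Borel subgroup and a maximal torus of $G$, \emph{adapted} if $B_H=B\cap H$ and $T_H=T\cap H$ are a Borel subgroup and a maximal torus of $H$. For $H=G^\sigma$ every $\sigma$-stable pair is adapted \cite{St}.

Fix an adapted pair. Let $P\supset P_+$ be the weight lattice and the set of dominant weights, and let $W$ be the Weyl group, with longest element $w_\circ$. We write $\alpha_i$, $\omega_i$, $s_i$, $i\in I$, for the simple roots, fundamental weights and simple reflections. Every $\gamma\in P$ is an extremal weight of $V_\beta$ for a unique $\beta\in P_+$. The \emph{Demazure module} $E_\gamma\subset V_\beta$ is the $B$-submodule generated by a vector of weight $\gamma$.

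\begin{definition}\label{def:Sigma}
Let $\Sigma\subset P$ be the set of all $\gamma$ such that $E_\gamma$ carries a nonzero $B_H$-invariant linear form.
\end{definition}

We realize the crystal $\BB(\beta)$ of $V_\beta$ as the set of Lakshmibai--Seshadri (LS) paths $\pi:[0,1]\to P\otimes\RR$ of shape $\beta$ \cite{Li}. The \emph{initial direction} of $\pi$ is $\iota(\pi)=\pi'(0)\in W\beta$. For $\chi\in P_+$, the path $\pi$ is \emph{$\chi$-dominant} if $\chi+\pi(t)$ is dominant for all $t$. The following is our main result.

\begin{theorem}\label{th:rule}
Let $H\subset G$ be a connected reductive spherical subgroup and let $(B,T)$ be an adapted pair. Let $\lambda,\chi\in P_+$ and $\mu=\chi|_{T_H}$. Then $m_{\lambda,\mu}$ is the number of LS paths $\pi\in\bigsqcup_{\beta\in P_+}\BB(\beta)$ such that:
\begin{enumerate}[{\rm(i)}]
\item $\pi$ is $\chi$-dominant and $\chi+\pi(1)=\lambda$;
\item $-\iota(\pi)\in\Sigma$.
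\end{enumerate}
\end{theorem}

The paths of shape $\beta$ satisfying (i) count the multiplicity of $V_\lambda$ in $V_\chi\otimes V_\beta$ \cite{Li}. Thus the theorem has the form of Littlewood's restriction rule \cite{Lit}, which is a sum of Littlewood--Richardson coefficients over $\beta$. Condition (ii) takes the place of both his evenness condition on $\beta$ and his stable range.

For fixed subgroups, Theorem~\ref{th:rule} computes all the multiplicities, by the following lemma (see Section~\ref{subs:lift}).

\begin{lemma}\label{le:lift}
Let $H=G^\sigma$, and let $\mu$ be a dominant weight of $H$ with respect to some $B_H\supset T_H$. Then there are a $\sigma$-stable pair $(B,T)$ with $B\cap H=B_H$, $T\cap H=T_H$, and a $B$-dominant weight $\chi$ such that $\chi|_{T_H}=\mu$.
\end{lemma}

Theorem~\ref{th:rule} is a consequence of a property of Demazure modules. For a finite-dimensional $B$-module $M$, let $\cL(M)=G\times_BM^*$ be the associated vector bundle on $G/B$. We use the same symbol for its restriction to $Y=H/B_H$.

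\begin{theorem}\label{th:vanishing}
Let $H$ and $(B,T)$ be as in Theorem~\ref{th:rule}. For every $\gamma\in P$:
\begin{enumerate}[{\rm(i)}]
\item the space $\HH^0(Y,\cL(E_\gamma))^H=(E_\gamma^*)^{B_H}$ has dimension at most one;
\item $\HH^j(Y,\cL(E_\gamma))^H=0$ for all $j>0$.
\end{enumerate}
\end{theorem}

We prove Theorems~\ref{th:rule} and~\ref{th:vanishing} in Section~\ref{sect:spherical}.

To make the rule combinatorial it remains to determine $\Sigma$. We begin with symmetric pairs.

\begin{definition}\label{def:datum}
A \emph{datum} is a triple $(\theta,\varepsilon,\Lambda)$, where $\theta$ is an automorphism of the root system with $\theta^2=1$, $\varepsilon$ is a function from the $\theta$-fixed roots to $\{\pm1\}$, and $\Lambda$ is a subgroup of $P$. For $i\in I$ we define a new datum $(\theta,\varepsilon,\Lambda)*i$ as follows.
\begin{enumerate}[(a)]
\item If $\theta\alpha_i$ is positive and different from $\alpha_i$, it is $(s_i\theta s_i,\ \varepsilon\circ s_i,\ s_i\Lambda)$.
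\item If $\theta\alpha_i=\alpha_i$ and $\varepsilon(\alpha_i)=-1$, it is $(s_i\theta,\ \varepsilon',\ \Lambda+\ZZ\alpha_i)$. Here $\varepsilon'(\delta)=-\varepsilon(\delta)$ if $\delta+\alpha_i$ is a root, and $\varepsilon'(\delta)=\varepsilon(\delta)$ otherwise.
\item If $\theta\alpha_i=-\alpha_i$, it is $(\theta,\ \varepsilon,\ \{\nu\in\Lambda:\lr{\nu,\alpha_i^\vee}\in2\ZZ\})$.
\item In all other cases it is $(\theta,\varepsilon,\Lambda)$.
\end{enumerate}
In (b), the roots fixed by $s_i\theta$ are the $\theta$-fixed roots orthogonal to $\alpha_i$, so $\varepsilon'$ is well defined.
\end{definition}

An involution $\sigma$ preserving $(B,T)$ has an \emph{initial datum} $(\theta,\varepsilon,(1-\theta)P)$. Here $\theta$ is the action of $\sigma$ on $P$, and $\varepsilon(\delta)$ is the sign by which $\sigma$ acts on the root space $\lie g_\delta$. For a word $\ii=(i_1,\dots,i_m)$ let $\Lambda_\ii$ be the lattice obtained from the initial datum by applying $*i_1$, then $*i_2$, and so on.

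\begin{theorem}\label{th:symmetric}
Let $\sigma$ be an involution, $H=G^\sigma$, and let $(B,T)$ be $\sigma$-stable. Let $\ii$ be a reduced word for $w\in W$ and let $\beta\in P_+$. Then $w\beta\in\Sigma$ if and only if $\beta\in\Lambda_\ii$.
\end{theorem}

Thus condition (ii) of Theorem~\ref{th:rule} is governed by finitely many lattices, one for each $w\in W$. For $w=w_\circ$ the theorem describes the simple $G$-modules with an $H$-fixed vector, which is the Cartan--Helgason theorem. We prove Theorem~\ref{th:symmetric} in Section~\ref{sect:symmetric}, where we also work out the pair $(SL_3,SO_3)$.

For the admissible foldings of simple Lie algebras, including triality, the answer has a closed form. Define $J\subset I$ by the following table, in Bourbaki's numbering.
$$
\begin{array}{c|c|c|c|c}
(\lie g,\lie g^\sigma)&(\lie{sl}_{2n},\lie{sp}_{2n})&(\lie{so}_{2n+2},\lie{so}_{2n+1})&(E_6,F_4)&(\lie{so}_8,G_2)\\ \hline
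J&\{2,4,\dots,2n-2\}&\{1\}&\{1,6\}&\{1,3,4\}
\end{array}
$$
We write $\nu\ge\nu'$ if $\nu-\nu'$ is a sum of positive roots, and $\rho^\vee$ for the half-sum of the positive coroots.

\begin{theorem}\label{th:folding}
Let $\sigma$ be the diagram automorphism giving one of these pairs. Let $\lambda,\chi\in P_+$ and $\mu=\chi|_{T_H}$. Then $m_{\lambda,\mu}$ is the number of LS paths $\pi$ such that:
\begin{enumerate}[{\rm(i)}]
\item $\pi$ is $\chi$-dominant and $\chi+\pi(1)=\lambda$;
\item the shape of $\pi$ has the form $\beta=\sum_{i\in J}a_i\omega_i$;
\item if $\iota(\pi)=w\beta$ and $a_i>0$, then $w\omega_i\ge\delta$ for some $\delta\in W\omega_i$ with $\delta|_{T_H}=0$.
\end{enumerate}
For the last three pairs, {\rm(iii)} says that $\lr{w\omega_i,\rho^\vee}\ge0$ whenever $a_i>0$.
\end{theorem}

This theorem is proved in Section~\ref{sect:folding}. The remaining diagram automorphism, that of $\lie{sl}_{2n+1}$, is covered by Theorem~\ref{th:symmetric}.

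\begin{remark}
Weyl's character formula expresses $m_{\lambda,\mu}$ as an alternating sum. For symmetric pairs, Kostant \cite{Kos} identified it with the dimension of a space of solutions of linear equations. Positive rules are known for the classical symmetric pairs in a stable range \cite{Lit,HTW}. Outside that range they were found for several classical families by Sundaram \cite{Su}, Kwon \cite{Kw}, and Jang and Kwon \cite{JK}. These rules impose extra conditions on Littlewood--Richardson tableaux, and they are the closest predecessors of Theorem~\ref{th:rule}.

For $(\lie{sl}_{2n},\lie{sp}_{2n})$ there are also a path rule, conjectured by Naito and Sagaki and proved by Schumann and Torres \cite{NS,ST}, and Watanabe's rule coming from quantum symmetric pairs \cite{Wa}. The pair $(\lie{so}_8,G_2)$ can be treated in two steps using \cite{McG}. To our knowledge no uniform positive rule was known, and no explicit positive rule at all for pairs such as $(E_6,F_4)$, $(E_6,C_4)$, $(E_7,A_7)$ and $(E_8,D_8)$.
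\end{remark}

\begin{remark}
The combinatorial half of our proof uses the theory of excellent filtrations of Joseph, Polo, van der Kallen and Mathieu (see \cite{vdK1,Ma}), in its crystal form \cite{LLM,Jo}. Van der Kallen \cite{vdK2} applied related methods to good filtrations for fixed subgroups in positive characteristic. The varieties in Section~\ref{subs:BS} were used to study orbit closures by Barbasch and Evens \cite{BE} and by Brion \cite{Br2}. The operation on $(\theta,\varepsilon)$ in Definition~\ref{def:datum} is the monoid action of Richardson and Springer \cite{RS}, and the parity condition in (c) parallels that of Lusztig and Vogan \cite{LV}.
\end{remark}

\section{General properties of Demazure modules and fixed subgroups}\label{sect:prelim}

\subsection{Demazure characters and paths}\label{subs:paths}
The Demazure operators on $\ZZ[P]$ are
$$D_if=\frac{f-e^{-\alpha_i}s_if}{1-e^{-\alpha_i}},\qquad D_w=D_{i_1}\cdots D_{i_m},$$
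where $(i_1,\dots,i_m)$ is a reduced word for $w$. Put $\kappa_\gamma=\ch E_\gamma$. The Demazure character formula \cite[\S3.3]{BK} states that $\kappa_{w\beta}=D_we^\beta$ for $\beta\in P_+$. Hence $D_{w_\circ}\kappa_{w\beta}=\ch V_\beta$, and
\begin{equation}\label{eq:Dkappa}
D_i\kappa_\gamma=\begin{cases}\kappa_{s_i\gamma},&\lr{\gamma,\alpha_i^\vee}>0,\\ \kappa_\gamma,&\lr{\gamma,\alpha_i^\vee}\le0.\end{cases}
\end{equation}

Let $\preceq$ be the Bruhat order on each orbit $W\beta$, with smallest element $\beta$. Weights in different orbits are regarded as incomparable. The character $\kappa_\gamma$ is $e^\gamma$ plus terms $e^\nu$ for which either $\nu\prec\gamma$, or the dominant conjugate of $\nu$ is smaller than that of $\gamma$. So the $\kappa_\gamma$, $\gamma\in P$, form a basis of $\ZZ[P]$.

Define $A_\gamma=\sum_{\iota(\pi)=\gamma}e^{\pi(1)}$, the sum being over LS paths. Littelmann's form of the Demazure character formula \cite[\S5]{Li} is
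\begin{equation}\label{eq:atoms}
\kappa_\gamma=\sum_{\gamma'\preceq\gamma}A_{\gamma'}.
\end{equation}
In particular the $A_\gamma$ also form a basis, and $A_\beta=e^\beta$ for $\beta\in P_+$.

We need the decomposition theorem of Lakshmibai, Littelmann and Magyar \cite{LLM} and Joseph \cite{Jo}. It says that the tensor product of a highest weight element with a Demazure crystal is a disjoint union of Demazure crystals. In terms of characters, for $\chi\in P_+$ and $\gamma\in P$,
\begin{equation}\label{eq:excellent}
e^\chi\kappa_\gamma=\sum_\pi\kappa_{\nu(\pi)},
\end{equation}
where $\pi$ runs over the $\chi$-dominant LS paths with $\iota(\pi)\preceq\gamma$, and $\nu(\pi)$ is a certain $W$-conjugate of $\chi+\pi(1)$. Apply $D_{w_\circ}$ and invert \eqref{eq:atoms}. This gives
\begin{equation}\label{eq:refinedLR}
D_{w_\circ}(e^\chi A_\gamma)=\sum_{\substack{\iota(\pi)=\gamma\\ \pi\ \chi\text{-dominant}}}\ch V_{\chi+\pi(1)}.
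\end{equation}

\subsection{Duality}
For $f,g\in\ZZ[P]$, expand $D_{w_\circ}(fg)$ in irreducible characters and let $(f\mid g)$ be the coefficient of the trivial character. The next lemma is the character version of van der Kallen's duality \cite{vdK1}; see also \cite{FL} for the classical types. We include a proof.

\begin{lemma}\label{le:duality}
For all $\gamma,\nu\in P$ we have $(A_\nu\mid\kappa_\gamma)=\delta_{\nu,-\gamma}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:DA}
A_{s_i\nu}=(D_i-1)A_\nu\qquad\text{if }\lr{\nu,\alpha_i^\vee}>0.
\end{equation}
Let $D'$ be the linear map which sends $A_\nu$ to $A_\nu+A_{s_i\nu}$, to $A_\nu$, or to $0$, according as $\lr{\nu,\alpha_i^\vee}$ is positive, zero or negative. Put $\Omega=\{\nu:\nu\preceq\gamma\}$. By \eqref{eq:atoms}, $D'\kappa_\gamma$ is the sum of the $A_\nu$ over $\Omega\cup s_i\Omega$. By the lifting property of the Bruhat order, this set is the interval below the larger of $\gamma$ and $s_i\gamma$. Comparison with \eqref{eq:Dkappa} gives $D'=D_i$, which proves \eqref{eq:DA}.

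Next, $D_i$ is self-adjoint for $(\cdot\mid\cdot)$. Indeed, $D_{w_\circ}=D_{w_\circ}D_i$, and $D_i(g\,D_if)=(D_if)(D_ig)$ is symmetric in $f$ and $g$.

We now use induction on $\nu$ in the Bruhat order. Let $\nu$ be dominant. By \eqref{eq:excellent}, $(e^\nu\mid\kappa_\gamma)$ counts the $\nu$-dominant paths $\pi$ with $\iota(\pi)\preceq\gamma$ and $\nu+\pi(1)=0$. The trivial module occurs in $V_\nu\otimes V_\beta$ only for $\beta=-w_\circ\nu$, and then once. So the only $\nu$-dominant LS path with endpoint $-\nu$ is $t\mapsto-t\nu$. Its initial direction $-\nu$ is the largest element of its orbit, so $(e^\nu\mid\kappa_\gamma)=\delta_{\nu,-\gamma}$.

Suppose that the lemma holds for $\nu$ and that $\lr{\nu,\alpha_i^\vee}>0$. Then
$$(A_{s_i\nu}\mid\kappa_\gamma)=(A_\nu\mid(D_i-1)\kappa_\gamma).$$
If $\lr{\gamma,\alpha_i^\vee}\le0$, this is zero, and $s_i\nu\ne-\gamma$. If $\lr{\gamma,\alpha_i^\vee}>0$, then $\nu\ne-\gamma$, and the right-hand side equals $\delta_{\nu,-s_i\gamma}=\delta_{s_i\nu,-\gamma}$.
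\end{proof}

\subsection{Fixed subgroups and proof of Lemma~\ref{le:lift}}\label{subs:lift}
The centralizer $T$ of $T_H$ in $G$ is a maximal torus \cite[Lemma 8.1]{Kac}. It is $\sigma$-stable, and $T^\sigma=T\cap H=T_H$. Using the Killing form of $\lie g$, regard $\mu$ as a vector in the real span of the cocharacters of $T_H$.

No root of $G$ vanishes on this span. So we can choose in it a vector $\xi$, arbitrarily close to $\mu$, which is regular for $G$ and strictly dominant for $B_H$. Let $B\supset T$ be the Borel subgroup whose roots are positive on $\xi$. It is $\sigma$-stable, $B\cap H=B_H$, and $\mu$ lies in its closed dominant chamber.

The automorphism $\sigma$ permutes the simple coroots, which form a basis of the cocharacter lattice of $T$. Hence the sums $h_r=\sum_{i\in r}\alpha_i^\vee$ over the $\sigma$-orbits $r\subset I$ form a basis of the cocharacter lattice of $T_H$. The integers $\mu(h_r)$ are nonnegative. Choose $i_r\in r$ for each $r$ and put $\chi=\sum_r\mu(h_r)\omega_{i_r}$. Then $\chi$ is dominant and restricts to $\mu$.\qed

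\section{Spherical subgroups and proof of Theorems~\ref{th:rule} and~\ref{th:vanishing}}\label{sect:spherical}

In this section $H$ is connected, reductive and spherical. Then $H$ has finitely many orbits in $\cB=G/B$ \cite{Br1,Vi}. We write $B_x$ for the stabilizer in $G$ of $x\in\cB$, and $H_x$ for the stabilizer in $H$ of a point $x$ of any $H$-variety. Let $p_i:\cB\to\cP_i$ be the $\PP^1$-bundle attached to $\alpha_i$. Put $\cL_\nu=\cL(\CC_\nu)$, so that $\HH^0(\cB,\cL_\beta)=V_\beta^*$ for $\beta\in P_+$. Pullbacks of $\cL_\nu$ are denoted by the same symbol.

\subsection{Bott--Samelson varieties over the closed orbit}\label{subs:BS}
Let $Z$ be a projective $H$-variety with an equivariant morphism $f:Z\to\cB$. Put $\cK(Z)=Rf_*\cO_Z$, an object of the derived category of $H$-equivariant coherent sheaves on $\cB$. By the projection formula, $\cK(Z)$ determines the $H$-modules $\HH^j(Z,\cL_\nu)$. We map $Z\times_{\cP_i}\cB$ to $\cB$ by the second projection. Flat base change gives
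\begin{equation}\label{eq:basechange}
\cK(Z\times_{\cP_i}\cB)\cong p_i^*Rp_{i*}\cK(Z).
\end{equation}

For a reduced word $\ii=(i_1,\dots,i_m)$ of $w$ put
$$Y_\ii=Y\times_{\cP_{i_1}}\cB\times_{\cP_{i_2}}\cdots\times_{\cP_{i_m}}\cB,$$
mapped to $\cB$ by the last projection. Then $Y_\ii=H\times_{B_H}X_\ii$, where $X_\ii$ is the Bott--Samelson resolution of the Schubert variety $X_w=\overline{BwB/B}$. For $\beta\in P_+$ one has $\HH^0(X_\ii,\cL_\beta)=E_{w\beta}^*$, and the higher cohomology vanishes \cite[\S\S3.1--3.3]{BK}. Therefore
\begin{equation}\label{eq:BS}
\HH^j(Y,\cL(E_{w\beta}))\cong\HH^j(Y_\ii,\cL_\beta),\qquad j\ge0.
\end{equation}

\subsection{Models}
In general $H$ has no dense orbit in $Y_\ii$. We now replace $Y_\ii$ by a variety which has one.

\begin{definition}
A \emph{model} is a smooth irreducible projective $H$-variety $Z$ with an equivariant morphism $f:Z\to\cB$ which is generically finite onto its image.
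\end{definition}

The image of a model contains a dense $H$-orbit. The fibres over that orbit are finite, so its preimage is a dense $H$-orbit in $Z$. If $z$ lies in this orbit, then $H_z$ has finite index in $H_{f(z)}$.

\begin{proposition}\label{pr:step}
Let $Z$ be a model and $i\in I$. Choose $z$ in the dense orbit of $Z$ and put
$$x=f(z),\qquad y=p_i(x),\qquad S=H_z,\qquad S'=S\cdot H_y^\circ.$$
There is a model $Z*i$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $\cK(Z*i)\cong p_i^*Rp_{i*}\cK(Z)$.
\item The group $S'$ has a dense orbit in the line $p_i^{-1}(y)$. Each point $x'$ of that orbit is the image of a point of the dense orbit of $Z*i$ with stabilizer $S'\cap B_{x'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $S\subset H_y$ normalizes the identity component $H_y^\circ$, so $S'$ is a subgroup of finite index in $H_y$. Take the normalization of $\overline{Hy}\subset\cP_i$ in the function field of $H/S'$, and let $N$ be an equivariant resolution of it. Then $N$ is a smooth projective $H$-variety with dense orbit $H/S'$ and with a generically finite morphism $q:N\to\overline{Hy}$. Put
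$$Z*i=N\times_{\cP_i}\cB.$$
This is a $\PP^1$-bundle over $N$, and it is generically finite over its image in $\cB$. So it is a model, and in particular it has a dense orbit. Its open part over $H/S'$ is $H\times_{S'}p_i^{-1}(y)$. This proves (ii).

Let $\widetilde Z$ be an equivariant resolution of the closure in $Z\times N$ of the graph of $H/S\to H/S'$. Let $a:\widetilde Z\to Z$ and $b:\widetilde Z\to N$ be the projections. Then $p_ifa=qb$. Since $a$ is a birational morphism of smooth projective varieties, $Ra_*\cO_{\widetilde Z}=\cO_Z$.

The fibre of $b$ over the base point of $H/S'$ is smooth and contains $S'/S$ as a dense subset. Now $S'/S$ is homogeneous under the connected linear group $H_y^\circ$, and its dimension is $\dim H_y/H_x\le1$. So the general fibre of $b$ is a point or $\PP^1$.

We use the following case of Koll\'ar's theorem \cite[Theorem 7.1]{Kol}. If $b:\widetilde Z\to N$ is a surjective morphism of smooth projective varieties whose general fibre $F$ is connected and has $\HH^j(F,\cO_F)=0$ for $j>0$, then $Rb_*\cO_{\widetilde Z}=\cO_N$. It follows that
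$$Rp_{i*}\cK(Z)\cong R(qb)_*\cO_{\widetilde Z}\cong Rq_*\cO_N.$$
These isomorphisms are canonical, hence equivariant. Applying $p_i^*$ and flat base change gives (i).
\end{proof}

The closed orbit $Y$ is a model. Put $Z_\ii=(\cdots(Y*i_1)*\cdots)*i_m$. By \eqref{eq:basechange} and induction, $\cK(Z_\ii)\cong\cK(Y_\ii)$. Together with \eqref{eq:BS} this gives
\begin{equation}\label{eq:model}
\HH^j(Y,\cL(E_{w\beta}))^H\cong\HH^j(Z_\ii,\cL_\beta)^H,\qquad\beta\in P_+,\ j\ge0.
\end{equation}

\subsection{Vanishing on varieties with a dense orbit}
Let $Z$ be a smooth irreducible projective $H$-variety with an ample linearized line bundle $\cA$. We identify weights and coweights of $T_H$ by a rational inner product invariant under the Weyl group of $H$. We recall the Kirwan--Ness stratification of $Z$ \cite[\S\S12--13]{Ki}, taking the strata to be connected.

\begin{itemize}
\item There are finitely many strata. They are smooth and $H$-stable. They can be removed one at a time, each being closed in what remains, until only the open stratum is left.
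\item To a stratum $\cS$ are attached a one-parameter subgroup $\xi$ of $T_H$ and a component $C$ of the fixed locus $Z^\xi$. For the semistable stratum, if there is one, $\xi$ is trivial. Let $M$ be the centralizer of $\xi$ in $H$, and let $Q=M\ltimes U$ be the parabolic subgroup for which $\xi$ has positive weights on $\lie u=\operatorname{Lie}U$. Then
$$\cS\cong H\times_QC^+,\qquad C^+=\{z:\lim_{t\to0}\xi(t)z\in C^{ss}\},$$
where $C^{ss}$ is the semistable locus of an ample $M$-linearized line bundle on $C$. The limit map $C^+\to C^{ss}$ is a bundle of affine spaces. It is $Q$-equivariant, with $U$ acting trivially on the base.
\item Consider the convex hull of the weights of $T_H$ on the fibres of $\cA$ over $C^{T_H}$. The vector $-\xi$ is a positive multiple of the point of this hull closest to the origin.
\end{itemize}

We also use Teleman's vanishing theorem (\cite[\S2]{Te}, see also \cite[Theorem 3.29]{HL}) in the following form. Let $\cL$ be a linearized line bundle, and let $\cS$ be a stratum of positive codimension such that $\xi$ acts on $\cL|_C$ with weight $\le0$. Then the local cohomology of $\cL$ along $\cS$ has no $H$-invariants.

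\begin{proposition}\label{pr:dense}
Let $Z$ be a smooth irreducible projective $H$-variety with a dense orbit, and let $\cL$ be a globally generated linearized line bundle on $Z$. Then $\dim\HH^0(Z,\cL)^H\le1$, and $\HH^j(Z,\cL)^H=0$ for $j>0$.
\end{proposition}

\begin{proof}
The ratio of two nonzero invariant sections is an invariant rational function, hence constant. This proves the first assertion.

Fix an ample linearized bundle $\cA_0$, and stratify $Z$ using the ample bundle $\cA=\cL^n\otimes\cA_0$. We claim that for large $n$ the weight of $\xi$ on $\cL|_C$ is $\le0$ for every stratum.

For $p\in Z^{T_H}$ let $l_p$ and $a_p$ be the weights of $\cL$ and $\cA_0$ at $p$. They take finitely many values. The weight of $\xi$ on $\cL|_C$ is $(l_p,\xi)$ for any $p\in C^{T_H}$. If $0$ lies in the convex hull of these $l_p$, the weight is zero.

Otherwise that hull has distance at least $d$ from the origin, where $d>0$ is independent of $n$ and $C$. Let $r=\max_p|a_p|$, and let $v$ be the point closest to the origin in the convex hull of the $nl_p+a_p$, $p\in C^{T_H}$. Then $|v|\ge nd-r$ and $(nl_p+a_p,v)\ge|v|^2$. If $nd>2r$, we get
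$$n(l_p,v)\ge|v|\,(|v|-r)>0.$$
Since $-\xi$ is a positive multiple of $v$, the claim follows.

By Teleman's theorem, $\HH^j(Z,\cL)^H\cong\HH^j(\cS,\cL)^H$, where $\cS=H\times_QC^+$ is the open stratum. This stratum need not be semistable. Since $H$ has a dense orbit in $\cS$, the group $Q$ has one in $C^+$, and so $M$ has one in $C$. Consider the powers of the ample bundle defining $C^{ss}$. Any two of their nonzero $M$-invariant sections have proportional powers, so they have the same zero set. Hence $C^{ss}$ is the complement of an ample divisor, and both $C^{ss}$ and $C^+$ are affine. Put $R=\HH^0(C^+,\cL)$. Then
$$\HH^j(\cS,\cL)^H\cong\HH^j(Q,R)\cong\HH^j(\lie u,R)^M.$$

The weights of $\xi$ on the conormal bundle of $C^{ss}$ in $C^+$ are negative. Filtering $R$ by the order of vanishing along $C^{ss}$, we see that all weights of $\xi$ on $R$ are $\le0$. So for $j>0$ all its weights on $\Lambda^j\lie u^*\otimes R$ are negative. As $\xi$ lies in $M$, it follows that $\HH^j(\lie u,R)^M=0$.
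\end{proof}

\subsection{Proof of Theorems~\ref{th:vanishing} and~\ref{th:rule}}
For $\beta\in P_+$ the bundle $\cL_\beta$ is globally generated. So Theorem~\ref{th:vanishing} follows from \eqref{eq:model} and Proposition~\ref{pr:dense}. The equality of the two spaces in its part (i) is Frobenius reciprocity.

To prove Theorem~\ref{th:rule}, define a linear map $\Phi:\ZZ[P]\to\ZZ$ by
$$\Phi(\ch M)=\sum_j(-1)^j\dim\HH^j(Y,\cL(M))^H$$
for finite-dimensional $B$-modules $M$. This is well defined because the right-hand side is additive in exact sequences. Theorem~\ref{th:vanishing} gives
\begin{equation}\label{eq:zeroone}
\Phi(\kappa_\gamma)=\begin{cases}1,&\gamma\in\Sigma,\\0,&\gamma\notin\Sigma.\end{cases}
\end{equation}

Take $M=\CC_\chi\otimes V_\lambda^*$, so that $\cL(M)=\cL_\chi\otimes V_\lambda$. The weight $\mu$ is dominant for $H$, since it is the weight of a $B_H$-stable line in $V_\chi$. By the Borel--Weil--Bott theorem, the cohomology of $\cL(M)$ on $Y$ is $(V_\mu^H)^*\otimes V_\lambda$, in degree zero. Hence
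$$m_{\lambda,\mu}=\Phi(e^\chi\ch V_\lambda^*).$$
Expand the argument in the basis $\kappa_\gamma$ by Lemma~\ref{le:duality}, and apply \eqref{eq:zeroone}. We obtain
$$m_{\lambda,\mu}=\sum_{\gamma\in\Sigma}(A_{-\gamma}\mid e^\chi\ch V_\lambda^*).$$
The operator $D_{w_\circ}$ commutes with multiplication by $\ch V_\lambda^*$. So the summand is the coefficient of $\ch V_\lambda$ in $D_{w_\circ}(e^\chi A_{-\gamma})$. By \eqref{eq:refinedLR} this is the number of $\chi$-dominant LS paths with $\iota(\pi)=-\gamma$ and $\chi+\pi(1)=\lambda$. Theorem~\ref{th:rule} is proved.\qed

\begin{remark}
The multiplicity can also be read off from a single crystal. Apply \eqref{eq:excellent} to $\kappa_{-\lambda}=\ch V_\lambda^*$ and use \eqref{eq:zeroone}. This shows that $m_{\lambda,\mu}$ is the number of $\chi$-dominant $\pi\in\BB(-w_\circ\lambda)$ with $\nu(\pi)\in\Sigma$.
\end{remark}

\section{Symmetric pairs and proof of Theorem~\ref{th:symmetric}}\label{sect:symmetric}

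In this section $\sigma$ is an involution, $H=G^\sigma$, and $(B,T)$ is $\sigma$-stable.

\subsection{The datum of a model}
Let $Z$ be a model, $z$ a point of its dense orbit, $x=f(z)$ and $S=H_z$. The group $B_x$ contains a $\sigma$-stable maximal torus $T_x$ (see \cite{RS}). The pair $(B_x,T_x)$ is conjugate to $(B,T)$, and this identifies the character lattice of $T_x$ with $P$. Let $\theta$ be the action of $\sigma$ on this lattice, and let $\varepsilon(\delta)$ be the sign of $\sigma$ on the root space of a $\theta$-fixed root $\delta$. Put
$$F=S\cap T_x,\qquad\Lambda=\{\nu\in P:\nu|_F=1\}.$$
We call $(\theta,\varepsilon,\Lambda)$ \emph{a datum of $Z$}. For $Z=Y$ and $(B_x,T_x)=(B,T)$ we have $F=T^\sigma$ and $\Lambda=(1-\theta)P$. So the initial datum is a datum of $Y$.

The group $B_x\cap\sigma B_x$ is the semidirect product of $T_x$ and a unipotent group, both $\sigma$-stable. Hence $H_x=T_x^\sigma\ltimes U_x$, where $U_x$ is unipotent and therefore connected. Since $S$ has finite index in $H_x$,
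\begin{equation}\label{eq:stabilizer}
S=F\ltimes U_x,\qquad(T_x^\sigma)^\circ\subset F\subset T_x^\sigma.
\end{equation}
In particular $F$ contains $t\sigma(t)$ for all $t\in T_x$, so $\theta\nu=-\nu$ for all $\nu\in\Lambda$.

\begin{lemma}\label{le:sections}
Let $(\theta,\varepsilon,\Lambda)$ be a datum of a model $Z$, and let $\beta\in P_+$. Then $\HH^0(Z,\cL_\beta)^H\ne0$ if and only if $\beta\in\Lambda$.
\end{lemma}

\begin{proof}
The bundle $\cL_\beta$ has a nonzero invariant section $s$ on the dense orbit if and only if $S$ acts trivially on its fibre at $z$. By \eqref{eq:stabilizer} this means that $\beta\in\Lambda$. It remains to show that such an $s$ extends to $Z$.

Since $\theta\beta=-\beta$, the twist of $V_\beta$ by $\sigma$ has the extremal weight $-\beta$, so it is isomorphic to $V_\beta^*$. Thus $V_\beta$ has a nondegenerate bilinear form with $(gv,\sigma(g)v')=(v,v')$ for $g\in G$. This form pairs the $T_x$-weight $\nu$ with the weight $-\theta\nu$. So it is nonzero on the line fixed by $B_x$, which has weight $\beta$.

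The $H$-invariant quadratic form $v\mapsto(v,v)$ therefore defines an invariant section of $\cL_{2\beta}$ on $\cB$ which does not vanish at $x$. On the dense orbit of $Z$ its pullback is a nonzero multiple of $s^2$. Hence $s^2$ has no poles on $Z$. As $Z$ is smooth, $s$ is regular on $Z$.
\end{proof}

\begin{lemma}\label{le:recursion}
If $(\theta,\varepsilon,\Lambda)$ is a datum of $Z$, then $(\theta,\varepsilon,\Lambda)*i$ is a datum of $Z*i$.
\end{lemma}

\begin{proof}
We use the notation of Proposition~\ref{pr:step}. Put $\ell=p_i^{-1}(y)$, and write $\alpha$ for the $i$th simple root of $(B_x,T_x)$. Let $G_\alpha\cong SL_2$ be the corresponding subgroup of $G$, and let $e_{\pm\alpha}$ be root vectors. The stabilizer $G_y$ of $y$ in $G$ is a parabolic subgroup with Levi factor $T_xG_\alpha$. Its unipotent radical acts trivially on $\ell$.

The group $G_y\cap\sigma G_y$ has the $\sigma$-stable Levi factor $L$, where $L=T_xG_\alpha$ if $\theta\alpha=\pm\alpha$, and $L=T_x$ otherwise. Hence $H_y=L^\sigma\ltimes U_y$ with $U_y$ unipotent. By \eqref{eq:stabilizer} we have $S'=F\cdot H_y^\circ$, and so $S'\cap L=F\cdot(L^\sigma)^\circ$.

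In each case we will find a point $x'$ in the dense $S'$-orbit of $\ell$ and a $\sigma$-stable maximal torus $T_{x'}\subset B_{x'}\cap L$. By Proposition~\ref{pr:step}(ii), the new lattice is then the annihilator of
$$F'=T_{x'}\cap\bigl(F\cdot(L^\sigma)^\circ\bigr).$$

$1^\circ$. \emph{$\theta\alpha$ is positive and different from $\alpha$.} Then $\sigma e_\alpha$ lies in the nilradical of $\operatorname{Lie}G_y$. So the subgroup $\exp\CC(e_\alpha+\sigma e_\alpha)$ of $H_y^\circ$ acts on $\ell$ as the root subgroup of $\alpha$, and is transitive on $\ell\setminus\{x\}$. Take for $x'$ the other $T_x$-fixed point of $\ell$, and put $T_{x'}=T_x$. Then $F'=F$, while the identification of the character lattice with $P$ changes by $s_i$. This is case (a) of Definition~\ref{def:datum}.

$2^\circ$. \emph{$\theta\alpha$ is negative and different from $-\alpha$.} In the same way $\exp\CC(e_{-\alpha}+\sigma e_{-\alpha})$ lies in $H_y^\circ$ and moves $x$. Take $x'=x$ and $T_{x'}=T_x$. Then $F'=F$ and the datum is unchanged, as in (d).

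$3^\circ$. \emph{$\theta\alpha=\alpha$ and $\varepsilon(\alpha)=1$.} Then $(L^\sigma)^\circ=(T_x^\sigma)^\circ G_\alpha$ is transitive on $\ell$. Take $x'=x$ and $T_{x'}=T_x$. Then $F'=F\cdot\alpha^\vee(\CC^\times)=F$. Again the datum is unchanged, as in (d).

$4^\circ$. \emph{$\theta\alpha=\alpha$ and $\varepsilon(\alpha)=-1$.} Now $\sigma$ acts on $G_\alpha$ as conjugation by $\operatorname{diag}(1,-1)$, and $(L^\sigma)^\circ=(T_x^\sigma)^\circ$. Let
$$c=\frac1{\sqrt2}\begin{pmatrix}1&-1\\1&1\end{pmatrix}\in G_\alpha,\qquad x'=cx,\qquad T_{x'}=cT_xc^{-1}.$$
The element $n=c^{-1}\sigma(c)=c^{-2}$ represents $s_i$. So $T_{x'}$ is $\sigma$-stable, and the new involution is $s_i\theta$. The point $x'$ is moved by $\alpha^\vee(\CC^\times)\subset S'$.

We have $T_x\cap T_{x'}=\ker\alpha$, and $c$ centralizes this group. Hence $F'=F\cap\ker\alpha$, with annihilator $\Lambda+\ZZ\alpha_i$. Finally, for a $\theta$-fixed root $\delta$ orthogonal to $\alpha$,
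$$\sigma(\Ad(c)e_\delta)=\varepsilon(\delta)\Ad(c)\Ad(n)e_\delta.$$
The vector $e_\delta$ has weight zero in a simple $G_\alpha$-module, of dimension $3$ if $\delta+\alpha$ is a root and of dimension $1$ otherwise. The element $n$ acts on it by $-1$ and by $1$ respectively. This is case (b).

$5^\circ$. \emph{$\theta\alpha=-\alpha$.} Then $\sigma$ exchanges the two root subgroups of $G_\alpha$ and inverts $\alpha^\vee(\CC^\times)$. So $G_\alpha^\sigma$ is a one-dimensional torus, and
$$G_\alpha^\sigma\cap B_x=\{1,\alpha^\vee(-1)\}.$$
In particular $G_\alpha^\sigma$ moves $x$. Take $x'=x$ and $T_{x'}=T_x$. Since $(L^\sigma)^\circ=(T_x^\sigma)^\circ G_\alpha^\sigma$, the group $F'$ is generated by $F$ and $\alpha^\vee(-1)$. This is case (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:symmetric}]
By Lemma~\ref{le:recursion}, the model $Z_\ii$ has a datum with lattice $\Lambda_\ii$. By \eqref{eq:model}, $w\beta\in\Sigma$ if and only if $\HH^0(Z_\ii,\cL_\beta)^H\ne0$. It remains to apply Lemma~\ref{le:sections}.
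\end{proof}

\subsection{The pair \texorpdfstring{$(SL_3,SO_3)$}{(SL3,SO3)}}
Let $\sigma$ be the diagram automorphism of $SL_3$. In the initial datum $\theta$ exchanges $\alpha_1$ and $\alpha_2$, and $\varepsilon(\alpha_1+\alpha_2)=-1$. Along the word $(1,2,1)$ we meet cases (a), (b), (c) in this order, and obtain
\begin{align*}
\Lambda_\emptyset&=\ZZ(\omega_1-\omega_2),&\Lambda_{(1)}&=\ZZ\omega_1,\\
\Lambda_{(1,2)}&=\ZZ\omega_1+2\ZZ\omega_2,&\Lambda_{(1,2,1)}&=2P.
\end{align*}
The word $(2,1,2)$ is symmetric to this one. So, writing $\beta=\beta_1\omega_1+\beta_2\omega_2$ for the shape, the allowed initial directions are:
\begin{itemize}
\item $\beta$, if $\beta_1$ and $\beta_2$ are even;
\item $s_1\beta$, if $\beta_2$ is even;
\item $s_2\beta$, if $\beta_1$ is even.
\end{itemize}

The weight $\chi=j\omega_1$ gives the $SO_3$-module of dimension $2j+1$. A path with initial direction $s_2\beta\ne\beta$ is never $\chi$-dominant. The remaining paths are $f_1^k\pi_\beta$ with $0\le k\le\beta_1$, where $\pi_\beta$ is the straight path and $f_1$ is the crystal operator. Such a path is $\chi$-dominant exactly when $k\le j$.

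For $\lambda=a\omega_1+b\omega_2$ we must have $\beta_1=a-j+2k$ and $\beta_2=b-k$. So the multiplicity is the number of integers $k$ with
$$0\le k\le b,\qquad k\equiv b\pmod 2,\qquad k\le j\le a+k,$$
where $k=0$ is allowed only if $j\equiv a\pmod2$. This is Elliott's rule \cite{El}. Its exceptional clause for $k=0$ comes from case (c) of Definition~\ref{def:datum}.

\section{Foldings and proof of Theorem~\ref{th:folding}}\label{sect:folding}

Let $(G,H)$ be one of the four pairs in the table. By \cite{Kr}, $(V_\beta^*)^H\ne0$ if and only if $\beta\in\sum_{i\in J}\ZZ_{\ge0}\,\omega_i$. For $i\in J$ let $\varphi_i$ be a nonzero element of $(V_{\omega_i}^*)^H=\HH^0(\cB,\cL_{\omega_i})^H$.

\begin{lemma}\label{le:extend}
Let $w\in W$ and $\beta\in P_+$. Then $w\beta\in\Sigma$ if and only if $\beta=\sum_{i\in J}a_i\omega_i$ and $\varphi_i$ is nonzero on $E_{w\omega_i}$ whenever $a_i>0$.
\end{lemma}

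\begin{proof}
Let $\ii$ be a reduced word for $w$. The image of $Y_\ii$ in $\cB$ is $H\cdot X_w$, and the cone over the image of $X_w$ in $\PP(V_{\omega_i})$ spans $E_{w\omega_i}$. So $\varphi_i$ is nonzero on $E_{w\omega_i}$ exactly when its pullback to $Y_\ii$ is nonzero. If the stated condition holds, then $\prod_i\varphi_i^{a_i}$ is a nonzero invariant section of $\cL_\beta$ on the irreducible variety $Y_\ii$. Hence $w\beta\in\Sigma$ by \eqref{eq:BS}.

Conversely, let $s$ be a nonzero invariant section of $\cL_\beta$ on $Y_\ii$. Since $\cL_\beta$ is globally generated on $\cB$, the domain $\bigoplus_{n\ge0}\HH^0(Y_\ii,\cL_{n\beta})$ is a finite module over $\bigoplus_{n\ge0}\HH^0(\cB,\cL_{n\beta})$. So there is a relation
$$s^k+r_1s^{k-1}+\cdots+r_k=0,\qquad r_n\in\HH^0(\cB,\cL_{n\beta}).$$
Projecting to $H$-invariants, we may assume that the $r_n$ are invariant. At least one $r_n$ has nonzero pullback to $Y_\ii$. Then $n\beta$, and hence $\beta$, is supported on $J$. Write $\beta=\sum_{i\in J}a_i\omega_i$. As $H$ is spherical, $r_n$ is a multiple of $\prod_i\varphi_i^{na_i}$. So $\varphi_i$ has nonzero pullback whenever $a_i>0$.
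\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:folding}]
Each $\omega_i$, $i\in J$, is minuscule. So $V_{\omega_i}$ has a basis of weight vectors $v_\delta$, $\delta\in W\omega_i$, and $E_{w\omega_i}$ is spanned by the $v_\delta$ with $\delta\ge w\omega_i$.

We claim that $\varphi_i(v_\delta)\ne0$ exactly when $\delta|_{T_H}=0$. This condition is necessary because $\varphi_i$ is $T_H$-invariant. We check sufficiency in each case.
\begin{itemize}
\item For $\lie{sl}_{2n}$, the form $\varphi_{2k}$ is the $k$th exterior power of the symplectic form. It is nonzero on the basis vectors indexed by the subsets stable under $a\mapsto2n+1-a$. These are the ones with $\delta|_{T_H}=0$.
\item For the two orthogonal pairs, $V_{\omega_i}$ has an invariant quadratic form. Its $T_H$-fixed subspace is a plane spanned by two isotropic weight vectors. The form $\varphi_i$ is the scalar product with a non-isotropic vector of this plane, so it is nonzero on both.
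\item For $E_6$, the module $V_{\omega_i}$ is the exceptional Jordan algebra or its dual, and $\varphi_i$ is the trace. The weight vectors fixed by $T_H$ are multiples of the three diagonal idempotents, each of which has trace $1$.
\end{itemize}

By Lemma~\ref{le:extend}, $w\beta\in\Sigma$ if and only if $\beta=\sum_{i\in J}a_i\omega_i$ and, whenever $a_i>0$, there is $\delta\in W\omega_i$ with $\delta\ge w\omega_i$ and $\delta|_{T_H}=0$. The map $-w_\circ$ permutes the $\omega_i$, $i\in J$. So $-w\beta\in\Sigma$ is equivalent to conditions (ii) and (iii) of the theorem. The first assertion now follows from Theorem~\ref{th:rule}.

For the last assertion, consider the last three pairs and call $\lr{\delta,\rho^\vee}$ the height of $\delta$. Since $\rho^\vee$ is fixed by $\sigma$, the weights trivial on $T_H$ have height zero. The orbit $W\omega_i$ has exactly two weights of height zero in the orthogonal cases and three for $E_6$. So these are precisely the weights trivial on $T_H$.

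Every weight of $V_{\omega_i}$ is joined to the lowest weight by a chain of weights in which each step subtracts a simple root. Hence $w\omega_i$ dominates a weight of height zero if and only if $\lr{w\omega_i,\rho^\vee}\ge0$.
\end{proof}

\end{document}
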